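\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\age}{\mathfrak{age}(1)}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
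\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bX}{\mathbf X}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}

\title[Simple modules over algebraic Lie algebras]{Classification of simple holonomic modules over algebraic Lie algebras, with applications to weight modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be the Lie algebra of an arbitrary complex linear algebraic group. We show that every simple $\g$-module is the space of global sections of a unique simple module over one of an explicit family of sheaves of twisted differential operators, and we determine which modules over these sheaves occur. This gives a classification of all simple holonomic $\g$-modules by irreducible connections. As an application we classify all simple weight modules with respect to a torus $\ft$, with arbitrary weight multiplicities, whenever $\frac12(\dim\g-\ind\g)-\dim\ad\ft\le1$. We also show that the classification of all simple modules over the $1$-spatial ageing algebra contains the same problem for the second Weyl algebra.
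\end{abstract}
\maketitle

\begin{center}
\parbox{110mm}{{\bf Keywords:} simple module, weight module, holonomic module, localization, ageing algebra}
\vspace{2mm}

\parbox{110mm}{{\bf Mathematics Subject Classification} 2020: 17B10, 17B35, 16S32}
\end{center}

\section{Introduction and description of the results}\label{s1}

Block \cite{B} described all simple modules over $\fsl_2$, the three-dimensional Heisenberg algebra and the two-dimensional non-abelian Lie algebra in terms of irreducible ordinary differential operators. For larger Lie algebras one usually restricts attention to weight modules. In the reductive case, those with finite dimensional weight spaces were classified by Mathieu \cite{M}. Without this finiteness assumption, progress has been made one algebra at a time. L\"u, Mazorchuk and Zhao \cite{LMZ} treated the ageing algebra $\age$. Bavula and Lu \cite{BL1,BL2,BL3} treated the Schr\"odinger algebra, the Euclidean algebra $\mathfrak e(3)$ and $\fsl_2\ltimes\C^2$. Very recently Grantcharov, Hartwig and Nguyen \cite{GHN} treated $\fsl_3$. Each of these papers rests on an explicit description of the centralizer of a Cartan subalgebra in the enveloping algebra.

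Our aim is a classification that applies to the Lie algebra $\g$ of every linear algebraic group, and hence to all perfect and all nilpotent finite dimensional Lie algebras. For reductive $\g$ the right tool is the localization theorem of Beilinson and Bernstein \cite{BB1}. We extend it to all $\g$. A new phenomenon appears, which is already visible in \cite{B} and in \cite[Lemma~1]{LMZ}: only some of the simple modules over the localized algebra come from simple $\g$-modules. We find the general form of this restriction. A module occurs precisely when it has a nonzero section killed by an element of $1+J$, for an explicitly constructed ideal $J$. Geometrically, the condition says that the $p$-support of the module is finite over $\g^*$ for large $p$.

There are three main results. Theorem~\ref{thmA} in Section~\ref{s3} is the localization theorem. It gives a bijection between \emph{all} simple $\g$-modules and those simple twisted $\cD$-modules on certain homogeneous spaces which satisfy the above condition.

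By Gabber's inequality \cite[Theorem~9.11]{KL}, a simple $\g$-module $M$ satisfies $2\GK M\ge\GK(U(\g)/\Ann M)$. We call $M$ \emph{holonomic} if equality holds. Theorem~\ref{thmB} in Section~\ref{s4} classifies all simple holonomic $\g$-modules.

In Section~\ref{s5} we fix the Lie algebra $\ft$ of a torus and put
\begin{equation}\label{eqc}
c(\g,\ft)=\tfrac12(\dim\g-\ind\g)-\dim\ad\ft,
\end{equation}
where $\ind\g$ is the minimal codimension of a coadjoint orbit. Theorem~\ref{thmC} classifies all simple weight modules when $c(\g,\ft)\le1$. All algebras in \cite{B,LMZ,BL1,BL2,BL3,GHN} have $c=1$, with $\ft=0$ in the case of \cite{B}.

As in Block's theorem, irreducible differential equations serve as parameters and are not classified further. For non-holonomic modules we obtain a reduction to $\cD$-modules, but not a list. The authors of \cite{LMZ} asked for all simple $\age$-modules. Corollary~\ref{corage} shows that already this list would have to include all simple modules over the second Weyl algebra.

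Our homogeneous spaces come from the inductive procedure of Mackey theory. It was developed for primitive ideals by Dixmier \cite{Di}, Duflo \cite{Du}, and Moeglin and Rentschler \cite{MR}, and the construction of triples in Section~\ref{s2} is a version of theirs. A simple module need not contain an eigenvector for an abelian ideal, so it need not be induced. In place of induction we use an Artin--Rees argument, which shows that a simple module is the \emph{full} space of sections of a sheaf on an orbit. For the notion of $p$-support see \cite{Bi}.

\section{Preliminaries}\label{s2}

Throughout, $G$ is a connected linear algebraic group over $\C$, $T\subset G$ is a torus (possibly trivial), and $U=U(\g)$. Lie algebras of groups are denoted by the corresponding gothic letters. All sheaves of modules are quasi-coherent. We write $\bA_m$ for the $m$-th Weyl algebra. Simple modules over algebras of countable dimension have only scalar endomorphisms, and we refer to this as Schur's lemma.

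For a closed subgroup $H\subset G$, let $H_u$ be its unipotent radical and $\fu$ the Lie algebra of $H_u$. A \emph{triple} $\tau=(H,\n,\psi)$ consists of such an $H$, an $H$-stable subspace $\n\subset\fu$ and an $H$-invariant $\psi\in\n^*$. Then $\ker\psi$ is an ideal of $\h$, and $\n/\ker\psi$ is central in $\q=\fu/\ker\psi$. Let $\q_2$ be the second term of the upper central series of $\q$, and let $\n^+\supset\n$ be the preimage in $\fu$ of the center of $\q_2$. We call $\tau$ \emph{terminal} if $\n^+=\n$.

If $\tau$ is not terminal, choose a linear extension $\psi^+$ of $\psi$ to $\n^+$ and let $H^+$ be its stabilizer in $H$. Since $[\n^+,\n^+]\subset\ker\psi$, the normal unipotent subgroup $\exp\n^+$ of $H$ lies in $H^+$. So $\tau^+=(H^+,\n^+,\psi^+)$ is a triple, called a \emph{successor} of $\tau$.

We only consider triples obtained from $(G,0,0)$ by a chain of successors. Such chains are finite, since $\n$ grows. Every $\ell\in\g^*$ determines a chain ending in a terminal triple, by taking restrictions of $\ell$ at each step. A triple determines the chain leading to it, because this is the beginning of the chain of any $\ell$ extending $\psi$.

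\begin{lem}\label{lem1}
If $\tau$ is terminal, then $[\fu,\fu]\subset\n$, and $\psi([\cdot,\cdot])$ induces a symplectic form on $W=\fu/\n$.
\end{lem}

\begin{proof}
Assume $\q\ne0$. Then $\mathfrak z=\n/\ker\psi$ is one-dimensional and is the center of both $\q_2$ and $\q$. The bracket is a nondegenerate form on $\q_2/\mathfrak z$, so $\q=\q_2+\mathfrak c$, where $\mathfrak c$ is the centralizer of $\q_2$. The ideal $\mathfrak c/\mathfrak z$ of the nilpotent algebra $\q/\mathfrak z$ meets its center trivially. Hence $\mathfrak c=\mathfrak z$ and $\q=\q_2$.
\end{proof}

Let $S\subset G$ be a closed subgroup and $\fk$ a proper $S$-stable ideal of $U(\fs)$. The sheaf $\cO_{G/S}\otimes U$ is a sheaf of algebras, with $[\xi,a]=\xi(a)$ for $\xi\in\g$ and $a\in\cO_{G/S}$. Let $\cA^G(S,\fk)$ be its quotient by the $G$-equivariant subsheaf with fiber $\fk U$ at the base point. The same definition applies to disconnected groups.

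\begin{lem}\label{lem2}
{\hspace{2mm}}
\begin{enumerate}[$($a$)$]
\item $\cA^G(S,\fk)$ is a sheaf of algebras containing $\cO_{G/S}$. Both this sheaf and its quotient by $\cO_{G/S}$ are torsion-free over $\cO_{G/S}$.
\item Let $S\subset H\subset G$, and let $Y_1\to G/H$ be an \'etale map which lifts to $G$. Then the pull-back of $\cA^G(S,\fk)$ to $Y_1\times_{G/H}G/S=Y_1\times H/S$ is $\cD_{Y_1}\boxtimes\cA^H(S,\fk)$.
\end{enumerate}
\end{lem}

\begin{proof}
Sections of the subbundle with fiber $U(\fs)$ commute with functions, since the stabilizer of a point acts by vector fields vanishing at that point. So our subsheaf is a right ideal. It is stable under $\ad\g$, hence two-sided. Equivariant sheaves on $G/S$ are unions of vector bundles, and $1\notin\fk U$ by the PBW theorem. Claim~(a) follows.

For claim~(b), note that $\cO_{G/S}\otimes U$ is the enveloping algebra of the Atiyah algebroid of the $S$-torsor $G\to G/S$, and that the ideal is generated by the bundle associated with $\fk$. So the construction depends only on the torsor and commutes with \'etale base change. The pulled-back torsor is $Y_1\times H\to Y_1\times H/S$.
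\end{proof}

We will use the following standard facts.

(F1) (See \cite{BB1}.) Let $\fr$ be reductive, with Borel subalgebra $\fb$ and flag variety $\cB$. A weight $\lambda$ defines a sheaf $\cD_\lambda$ on $\cB$. It is obtained by the above construction from the kernel of a $\rho$-shifted character $\lambda'$ of $U(\fb)$. We normalize the shift so that the central quotient $U(\fr)_\lambda=\Gamma(\cD_\lambda)$ depends only on the Weyl group orbit of $\lambda$, and so that the following holds whenever no positive coroot takes a negative integer value on $\lambda$. The functor $\Gamma$ is exact on $\cD_\lambda$-modules, and $\Gamma(\cD_\lambda\otimes_{U(\fr)_\lambda}N)=N$ for every $U(\fr)_\lambda$-module $N$. If $\lambda$ is also regular, then $\Gamma$ is an equivalence.

(F2) (See \cite{HTT,BB2}.) Let $D$ be an \'etale locally trivial ring of twisted differential operators on a smooth affine variety. Holonomic modules have finite length and are preserved by direct images under open embeddings. For an irreducible closed subvariety $Z$ of codimension $k$, Kashiwara's equivalence at the generic point of $Z$ involves a ring of twisted differential operators of the field $\C(Z)$. An \emph{irreducible connection} on $Z$ is a simple module $\cL$ over this ring which is finite dimensional over $\C(Z)$. Its direct image
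\[
E(Z,\cL)=\cL\otimes\C[\partial_1,\dots,\partial_k]
\]
is a $D$-module with a simple essential submodule. This gives a bijection between the pairs $(Z,\cL)$ and the simple holonomic $D$-modules. One recovers $E(Z,\cL)$ as the stalk at the generic point of the support.

(F3) (See \cite{MS} and \cite[Appendix~IV]{Bj}.) Over a filtered algebra whose associated graded algebra is commutative and finitely generated, the Gelfand--Kirillov dimension of a finitely generated module $P$ is the dimension of its characteristic variety $\Ch P$. If the associated graded algebra is a regular domain and $P$ is simple, then $\Ch P$ is equidimensional.

\section{Simple modules over $\g$}\label{s3}

For a triple $\tau=(H,\n,\psi)$ put $Y=G/H$ and $\cA=\cA^G(H,\fk)$, where $\fk$ is generated by all $\xi-\psi(\xi)$, $\xi\in\n$. Let $A$ be the image of $U$ in $\Gamma(Y,\cA)$, and put $C=A\cap\cO(Y)$. The corresponding objects for a successor carry the superscript $+$.

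If $\tau$ is not terminal, consider the affine bundle
\[
\varepsilon:\widetilde Y=G\times^H\{\chi\in(\n^+)^*\mid\chi|_\n=\psi\}\longrightarrow Y.
\]
Its $G$-orbits are the spaces $Y^+$, one for each $H$-orbit of successors. Sections of the bundle with fiber $\n^+$ commute in $\cA$, so we get a homomorphism $\varepsilon_*\cO_{\widetilde Y}\to\cA$. There is also a natural homomorphism $\cA\to\varepsilon_*\cA^+$, and the composition is restriction of functions to $Y^+$. In particular, $A^+$ is a quotient of $A$.

\begin{lem}\label{lem3}
There is a nonzero $f\in C$ such that $Y_f=\{f\ne0\}$ is affine and $\cO(Y_f)=C[f^{-1}]$. For any such $f$, the powers of $f$ form an Ore set in $A$, and $\cA(Y_f)=A[f^{-1}]$.
\end{lem}

\begin{proof}
We have $[f,[f,\g]]=0$, so $\ad f$ is locally nilpotent on $A$. This gives the Ore condition. Also $\cA(Y_f)=\cO(Y_f)A$, which proves the second assertion.

For $(G,0,0)$ take $f=1$. Suppose that $f$ has been found for $\tau$, and let $\tau^+$ be a successor. The variety $\widetilde Y_f=\varepsilon^{-1}(Y_f)$ is affine. Choose any $a\in\cO(\widetilde Y_f)$ which vanishes on the boundary of the orbit $Y^+$ but not on $Y^+$. For some $k$, the image of $f^ka$ in $\cA(Y_f)$ lies in $A$. Its image in $A^+$ is a function on a dense open set, hence belongs to $C^+$ by Lemma~\ref{lem2}(a).

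Put $f^+=f\cdot f^ka$. Then $Y^+_{f^+}$ is the principal open subset $\{a\ne0\}$ of $\overline{Y^+}\cap\widetilde Y_f$, so it is affine. Its regular functions have the form $b/a^j$ with $b\in\cO(\widetilde Y_f)$. The image of $b$ lies in $A[f^{-1}]$, so a power of $f^+$ multiplies $b/a^j$ into $C^+$.
\end{proof}

Fix such an $f$. Let $V\subset C$ be the finite dimensional space spanned by the translates $gf$, $g\in G$, and put
\[
J=AV=VA.
\]
The affine sets $Y_{gf}$ cover $Y$. For an $A$-module $M$, the localizations $M[(gf)^{-1}]$ glue to the $\cA$-module $\Delta M=\cO_Y\otimes_CM$. The functor $\Delta$ is exact, and $\Delta\Gamma N=N$ for every $\cA$-module $N$. We have $\Delta M=0$ if and only if each vector of $M$ is killed by a power of $V$. No nonzero vector of $\Gamma N$ is killed by $V$.

\begin{lem}\label{lem4}
Let $M$ be a finitely generated $A$-module with $JM=M$.
\begin{enumerate}[$($a$)$]
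\item Every submodule $M'$ of $M$ satisfies $JM'=M'$.
\item The map $M\to\Gamma\Delta M$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
Every $A$-module is a module over $\widetilde U=U(\g\ltimes V)$, where $V$ is abelian. Let $\mathcal C$ be the class of finitely generated $\widetilde U$-modules $P$ with $VP=P$. The Rees algebra $\bigoplus_{k\ge0}V^k\widetilde Uz^k$ is a quotient of $U(\g\ltimes(V\oplus V))$, so it is noetherian. For $P\in\mathcal C$, the module $P[z]$ is finitely generated over it. Hence so is $P'[z]$, for any submodule $P'\subset P$. Looking at a large degree we get $P'=VP'$. Thus $\mathcal C$ is closed under subquotients, which proves claim~(a).

The Koszul complex $\Hom(\bigwedge^\bullet V,M)$ is a complex of $\widetilde U$-modules, where $\g$ acts diagonally and $V$ acts on $M$. Its terms belong to $\mathcal C$. So its cohomology $H^\bullet(V,M)$ belongs to $\mathcal C$. But $V$ kills Koszul cohomology, and therefore $H^\bullet(V,M)=0$.

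The space $V$ acts locally nilpotently on the kernel and on the cokernel $Q$ of $M\to\Gamma\Delta M$. The kernel is zero because $H^0(V,M)=0$. In the exact sequence
\[
H^0(V,\Gamma\Delta M)\to H^0(V,Q)\to H^1(V,M)
\]
the outer terms vanish. Hence $Q=0$, and claim~(b) is proved.
\end{proof}

Let $N$ be a simple $\cA$-module. Then $G$, $Y$ and the coherent $\cO_Y\otimes U$-module $N$ are defined over a finitely generated subring $\Lambda\subset\C$. Consider their reductions at a closed point $s\in\Spec\Lambda$ of residue characteristic $p$. The elements $a^p$, for functions $a$, and $\xi^p-\xi^{[p]}$, for $\xi\in\g_s$, are central. They make $N_s$ a coherent sheaf on $Y_s\times\g_s^*$ (we omit Frobenius twists). Its support is the \emph{$p$-support} of $N$ at $s$.

\begin{lem}\label{lem5}
For a simple $\cA$-module $N$ the following are equivalent.
\begin{enumerate}[$($a$)$]
\item The $\g$-module $\Gamma N$ is simple.
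\item Every $v\in\Gamma N$ satisfies $v\in Jv$.
\item Some nonzero $v\in\Gamma N$ satisfies $v\in Jv$.
\item The $p$-support of $N$ is finite over $\g_s^*$ for all closed points $s$ of a dense open subset of $\Spec\Lambda$.
\end{enumerate}
The functor $\Gamma$ induces a bijection between such $N$ and the simple $A$-modules which are not killed by $J$.
\end{lem}

\begin{proof}
If $v\ne0$, then $Jv$ is a nonzero submodule of $\Gamma N$. So (a) implies (b). Since $\Gamma N\ne0$, (b) implies (c).

Assume (c) and put $M=Av$. Then $JM=M$ and $\Delta M=N$, so $M=\Gamma N$ by Lemma~\ref{lem4}(b). A nonzero submodule $M'$ has $\Delta M'=N$, hence contains $J^kM=M$ for large $k$. This proves (a).

Let now $M$ be a simple $A$-module with $JM\ne0$. Then $M=\Gamma\Delta M$ by Lemma~\ref{lem4}(b). A nonzero submodule $N'\subset\Delta M$ has $\Gamma N'=M$, so $N'=\Delta M$. Thus $\Delta M$ is simple, and the bijection follows.

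It remains to compare (c) and (d). Take any nonzero $v\in\Gamma N$ and put $M=Av$. Choose a finitely generated $G$-stable subalgebra $C'\subset C$ containing $V$, with $C'[f^{-1}]=\cO(Y_f)$. Then $Y$ is the complement of the zero set $\partial Y$ of $V$ in $\overline Y=\Spec C'$. Enlarge $\Lambda$ so that $M_\Lambda=U(\g_\Lambda)v$ is stable under a $\Lambda$-form of $C'$. By generic freeness we may assume that $M_\Lambda/V_\Lambda M_\Lambda$ and the cokernel of the injection $M_\Lambda\to\Hom(V_\Lambda,M_\Lambda)$ are free over $\Lambda$. Then $M_s$ has no $V_s$-torsion, and $V_sM_s=M_s$ if and only if $VM=M$.

View $M_s$ as a coherent sheaf on $\overline Y_s\times\g_s^*$. Its support is finite over $\g_s^*$, since $M_s$ is finitely generated over the $p$-center of $U(\g_s)$. Its support is the closure of the $p$-support of $N$, since there is no $V_s$-torsion. So the $p$-support is finite over $\g_s^*$ if and only if it is closed in $\overline Y_s\times\g_s^*$, that is, if and only if the support of $M_s$ misses $\partial Y_s\times\g_s^*$. By Nakayama's lemma this means $V_sM_s=M_s$, which is equivalent to $v\in Jv$.
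\end{proof}

We say that the simple $\g$-modules in Lemma~\ref{lem5} have \emph{type} $\tau$. By condition (a) this notion does not depend on $f$. It depends only on the $G$-conjugacy class of $\tau$, since conjugation just changes the base point of $Y$.

\begin{lem}\label{lem6}
Every simple $\g$-module $M$ has type $\tau$ for a terminal triple $\tau$, which is unique up to $G$-conjugacy.
\end{lem}

\begin{proof}
Every simple module has type $(G,0,0)$. By induction along chains, the following two steps suffice.

{\bf Step 1}: If $M$ has a non-terminal type $\tau$, then it has type $\tau^+$ for some successor.

Replace $f$ by a translate so that $P=M[f^{-1}]\ne0$. Then $P$ is a simple $\cA(Y_f)$-module. Put $B=\cO(\widetilde Y_f)$ and $\fp=\Ann_BP$. If $\fa\subset B$ is a $\g$-stable ideal, then $\fa P$ and the set of vectors killed by $\fa$ are submodules. Hence
\begin{equation}\label{eqa}
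\fa\not\subset\fp\quad\Longrightarrow\quad \fa P=P\ \text{ and }\ \fa v\ne0\text{ for all }0\ne v\in P.
\end{equation}
The minimal primes over the $\g$-stable ideal $\fp$ are $\g$-stable, and some product of them kills $P$. By \eqref{eqa}, $\fp$ is prime. The closure $Z\subset\widetilde Y$ of its zero set is $G$-stable, because $G$ is connected.

Let $r\in\C(Z)^G$, and let $\fa$ be the ideal of all $b\in B$ with $rb\in B/\fp$. By \eqref{eqa}, the formula $\sum b_iv_i\mapsto\sum(rb_i)v_i$, with $b_i\in\fa$, gives a well-defined endomorphism of $P$. It is scalar by Schur's lemma, so $r$ is constant. By Rosenlicht's theorem $Z$ has a dense orbit $Y^+$.

Apply \eqref{eqa} to the ideal of $Z\setminus Y^+$ in $B$. This ideal is finitely generated, so it contains an element $a$ which does not act locally nilpotently on $P$. Use this $a$ to construct $f^+$ as in Lemma~\ref{lem3}. Then $P[a^{-1}]$ is a nonzero module over $\cO(Y^+_{f^+})\otimes U$. The defining relations of $\cA^+$ hold on it, since sections of the bundle with fiber $\n^+$ act as the corresponding functions on $\widetilde Y$. The map $M\to P[a^{-1}]$ is nonzero, hence injective. So $M$ is an $A^+$-module with $f^+M\ne0$.

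{\bf Step 2}: If $M$ has type $\tau^+$, then it has type $\tau$, and the orbit $Y^+\subset\widetilde Y$ is determined by $M$ and $\tau$.

Write $M=\Gamma(Y^+,N^+)$. This is an $A$-module, and $VM\ne0$ because $V$ has no common zeros on $Y^+$. So $M$ has type $\tau$. In the notation of Step~1 we have $P=N^+(Y^+\cap\widetilde Y_f)$, and $B$ acts through restriction to $Y^+$. Hence $Z\subset\overline{Y^+}$. Since $P\ne0$, the set $Z$ meets $Y^+$. Thus $Y^+$ is the dense orbit of $Z$.
\end{proof}

From now on $\tau$ is terminal. Put $2m=\dim W$ and choose a Levi decomposition $H=R\ltimes H_u$. The group $R$ may be disconnected. Identify $W$ with an $R$-stable complement of $\n$ in $\fu$. By Lemma~\ref{lem1}, the quotient of $U(\fu)$ by the relations $\xi=\psi(\xi)$, $\xi\in\n$, is $\bA_m$. The algebra $\fr$ acts on it by commutators with quadratic elements, via $\fr\to\mathfrak{sp}(W)\subset\bA_m$. Subtracting these quadratic elements gives an isomorphism
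\begin{equation}\label{eqb}
U(\h)/(\xi-\psi(\xi)\mid\xi\in\n)\cong\bA_m\otimes U(\fr),
\end{equation}
where $H$ acts on the second factor through $R$.

Call a weight $\lambda$ of $\fr$ \emph{dominant} if its values on positive coroots are nonnegative for the lexicographic order on $\C=\mathbb R\oplus i\mathbb R$. Each Weyl group orbit contains exactly one dominant weight, and (F1) applies to it. The normalizer $N_R(\fb)$ permutes the dominant weights through the finite group $R/R^\circ$. A \emph{block} is a pair $(\tau,\lambda)$, where $\tau$ runs over representatives of the conjugacy classes of terminal triples and $\lambda$ runs over representatives of the $R/R^\circ$-orbits of dominant weights.

Given a block, let $S$ be the product of $H_u$ and the stabilizer of $\lambda$ in $N_R(\fb)$. Let $\fk_\lambda$ be the kernel of the map $U(\fs)\to\bA_m\otimes U(\fb)\to\bA_m$ given by \eqref{eqb} and $\lambda'$. Put
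\[
X=G/S,\qquad\cD=\cA^G(S,\fk_\lambda),\qquad d=\dim X+m,
\]
and let $\pi:X\to Y$ be the projection. There is a natural homomorphism $\cA\to\pi_*\cD$.

\begin{lem}\label{lem7}
{\hspace{2mm}}
\begin{enumerate}[$($a$)$]
\item Fix $\tau$. The functors $\pi_*$ give a bijection from the disjoint union, over the blocks $(\tau,\lambda)$, of the sets of simple $\cD$-modules $\cN$ with $\pi_*\cN\ne0$ onto the set of simple $\cA$-modules. If $\lambda$ is regular, then $\pi_*\cN\neq0$ for all $\cN\ne0$.
\item The variety $X$ is covered by $T$-stable affine open sets $X_1,\dots,X_n$ such that $\cD(X_i)$ is an \'etale locally trivial ring of twisted differential operators on $\bX_i=X_i\times\C^m$. The subring $\cO(\bX_i)$ is $T$-stable, and $T$ acts diagonally on the coordinates of $\C^m$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $H/S$ is a disjoint union of copies of $\cB$, indexed by the weights $\mu$ in the orbit of $\lambda$. By \eqref{eqb}, the sheaf $\cA^H(S,\fk_\lambda)$ equals $\bA_m\otimes\cD_\mu$ on the copy indexed by $\mu$. By Lemma~\ref{lem2}(b), \'etale locally on $Y$ we have
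\begin{equation}\label{eqloc}
\cA=\cD_{Y_1}\otimes\bA_m\otimes U(\fr),\qquad
\cD=\prod_\mu\cD_{Y_1}\boxtimes(\bA_m\otimes\cD_\mu).
\end{equation}
Distinct $\mu$ have distinct central characters. By (F1) and the Chinese remainder theorem, $\pi_*\cD$ is the quotient of $\cA$ by the ideal associated with the ideal $I_\lambda$ of these characters in the center $Z(\fr)$ of $U(\fr)$.

The algebra $Z(\fr)^R$ maps to the center of $\cA$. So it acts on a simple $\cA$-module $N$ by a character, which singles out one $\lambda$. A power of $I_\lambda$ lies in the ideal generated by the kernel of this character. Since $N$ is simple, it is a $\pi_*\cD$-module.

By \eqref{eqloc} and (F1), the functor $\pi_*$ from $\cD$-modules to $\pi_*\cD$-modules is exact, and its left adjoint $L$ satisfies $\pi_*L=\mathrm{id}$. Consequently $\pi_*$ takes a simple module to a simple module or to zero. Also, a simple $N$ is the image of a unique simple module, namely the quotient of $LN$ by its largest submodule killed by $\pi_*$. For regular $\lambda$ the functor is an equivalence. This proves claim~(a).

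Let $x\in X$. By Sumihiro's theorem \cite{Su}, $x$ has a $T$-stable affine neighborhood, which we shrink so that $Tx$ is closed in it. If $m=0$ we are done by \eqref{eqloc}. Otherwise consider the subbundle of $\cD$ with fiber $\q$. Its center is $\cO_X$. Its fiber at $x$ contains eigenvectors $w_j,w_j^*$, $1\le j\le m$, for the stabilizer $T_x$, which satisfy the canonical commutation relations. Extend their characters to $T$, so that $w_j$ and $w_j^*$ get opposite weights. Extend the vectors to sections of these weights, first on $Tx$ and then on the neighborhood. The symplectic Gram--Schmidt process preserves weights and only inverts invariant functions which are nonzero at $x$. So we may assume that the commutation relations hold on a $T$-stable affine neighborhood $X_i$.

\'Etale locally, this frame is obtained from the constant frame in \eqref{eqloc} by a morphism $\gamma$ to $\mathrm{Sp}(W)\ltimes\exp\q$. The Lie algebra of this group consists of the elements of degree at most two in $\bA_m$. Hence the gauge transformation $\xi\mapsto\xi-\xi(\gamma)\gamma^{-1}$ of first order operators extends $\gamma$ to an automorphism of $\cD$. It follows that $\cD(X_i)$ is the tensor product of the Weyl algebra on $w_j,w^*_j$ and its centralizer, and that the latter is an \'etale locally trivial ring of twisted differential operators on $X_i$. Taking $w_1,\dots,w_m$ as coordinates on $\C^m$ we obtain claim~(b).
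\end{proof}

Lemmas~\ref{lem5}, \ref{lem6} and \ref{lem7}(a) together prove our first main result.

\begin{thm}\label{thmA}
The assignment $\cN\mapsto\Gamma(X,\cN)$ is a bijection between
\begin{enumerate}[$($i$)$]
\item pairs consisting of a block and the isomorphism class of a simple $\cD$-module $\cN$ which has a nonzero global section killed by an element of $1+J$, and
\item isomorphism classes of simple $\g$-modules.
\end{enumerate}
The condition in $($i$)$ holds if and only if $\pi_*\cN$ is nonzero and its $p$-support satisfies Lemma~\ref{lem5}$($d$)$.
\end{thm}

\section{Simple holonomic modules}\label{s4}

Fix a block and a covering as in Lemma~\ref{lem7}(b). A $\cD$-module is called \emph{holonomic} if it is holonomic on each $\bX_i$. By (F3) this means that it is locally finitely generated of Gelfand--Kirillov dimension at most $d$. So the notion does not depend on the frames.

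Let $j:X_i\to X$ be the inclusion and $P$ a simple holonomic $\cD(X_i)$-module. Applying (F2) on each $\bX_l$, we see that $j_*P$ is holonomic and has finite length. Each of its nonzero submodules restricts to $P$. So its socle is the unique simple extension of $P$. In particular, a simple $\cD$-module is holonomic as soon as it is holonomic on an open set meeting its support.

\begin{lem}\label{lem9}
Let $M=\Gamma(X,\cN)$ be as in Theorem~\ref{thmA}. Then $M$ is holonomic if and only if $\cN$ is holonomic.
\end{lem}

\begin{proof}
For a module $P$ over an algebra $B$ put $\delta(P)=2\GK P-\GK(B/\Ann P)$.

{\bf Step 1}: Reduction to an algebra $\bA_k\otimes U(\fr)_\mu$.

The torsor $G\to Y$ is locally isotrivial \cite{Se}. Replace $f$ by a translate, multiplied by a suitable element of $C$. We may then assume that $M[f^{-1}]\ne0$ and that the torsor is trivial over a connected finite \'etale Galois cover $Y_1\to Y_f$.

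Both $M$ and $A/\Ann M$ embed into their localizations at $f$. The identity $\xi f^{-l}=f^{-l-1}(f\xi-l\xi(f))$ shows that a word of length $l$ in $\g$ and $f^{-1}$ has the form $f^{-l}u$, where $u\in A$ has degree bounded linearly in $l$. So localization changes neither Gelfand--Kirillov dimension, and $\delta(M)=\delta(M[f^{-1}])$.

By Galois descent and Clifford's theorem, the pull-back of $M[f^{-1}]$ to $Y_1$ is a finite direct sum of conjugate simple modules. Its annihilator is the pull-back of the annihilator. Characteristic varieties commute with \'etale pull-back, so by (F3) each summand has the same $\delta$ as $M$. By \eqref{eqloc}, a summand is a module over some $\cD(Y_1)\otimes\bA_m\otimes U(\fr)_\mu$.

Finally, embed $Y_1$ as a closed subvariety of an affine space and apply Kashiwara's equivalence. All two-sided ideals come from the factor $U(\fr)_\mu$, so both terms of $\delta$ increase by twice the codimension. We obtain a simple module $P$ over $B=\bA_k\otimes U(\fr)_\mu$ with $\delta(P)=\delta(M)$. The same operations turn $\cN$ into a simple $\bA_k\otimes\cD_\mu$-module $\cP$ on $\cB$ with $\Gamma\cP=P$. It is holonomic if and only if $\cN$ is.

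{\bf Step 2}: Comparison of $P$ and $\cP$.

Put the generators of $\bA_k$ in degree one, and put $\fr$ and vector fields on $\cB$ in degree two. The spectrum of $\mathrm{gr}\,B$ is the product of $\C^{2k}$ and the nilpotent cone. It has finitely many symplectic leaves, and they have finite fundamental groups. In this situation Losev \cite[Theorem~1.1(1)]{L} proved that $\Ch(B/\Ann P)$ is the closure of a leaf $\Omega$ which meets $\Ch P$, and that $2\dim\Ch P\ge\dim\Omega$.

Let $\sigma$ be the Springer map from $\C^{2k}\times T^*\cB$ to this spectrum, and put $e=k+\dim\cB$. We have $\sigma(\Ch\cP)=\Ch P$. Indeed, one inclusion holds because $P$ generates $\cP$. The other holds because $\mathrm{gr}\,\Gamma\cP\subset\Gamma(\mathrm{gr}\,\cP)$ and $\sigma$ is proper. We use three standard facts, see \cite{CG}. The fibers of $\sigma$ over $\Omega$ have dimension $e-\frac12\dim\Omega$. The symplectic form restricted to the preimage of a leaf is the pull-back of the form on the leaf. Subvarieties of an isotropic variety are isotropic.

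If $\delta(P)=0$, then the nonempty open subset $\Ch\cP\cap\sigma^{-1}(\Omega)$ of $\Ch\cP$ has dimension at most $e$. By (F3), $\cP$ is holonomic over an affine open set of $\cB$ meeting its support. Hence it is holonomic. Conversely, if $\cP$ is holonomic, then $\Ch\cP$ is Lagrangian. So $\Ch P\subset\overline\Omega$ meets each leaf in an isotropic subvariety. This gives $2\dim\Ch P\le\dim\Omega$, and $\delta(P)=0$.
\end{proof}

The next lemma allows one to test the condition involving $J$ without computing global sections.

\begin{lem}\label{lem10}
Let $\cN$ be a simple $\cD$-module with $\cN(X_i)\ne0$. Let $E$ be a $\cD(X_i)$-module containing $\cN(X_i)$ as an essential submodule. Then $\Gamma(X,\cN)$ is a simple $\g$-module if and only if
\begin{equation}\label{eqstar}
\pi_*\cN\ne0\quad\text{and}\quad v\in Jv\ \text{ for some }0\ne v\in E.
\end{equation}
\end{lem}

\begin{proof}
Since $\Gamma(X,\cN)\subset E$, the condition is necessary by Theorem~\ref{thmA}. Assume that it holds, and view $v$ as a global section of $j_*E$. The submodule $\cD v$ contains $\cN$. Since $\pi_*$ is exact and $\cA\to\pi_*\cD$ is onto, we get
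\[
0\ne\pi_*\cN\subset\cA v=\Delta(Av).
\]
Multiplying a nonzero global section of $\pi_*\cN$ by a large power of a suitable translate of $f$, we find a nonzero $v'\in Av\cap\Gamma(X,\cN)$. By Lemma~\ref{lem4}(a) we have $v'\in Jv'$, and Theorem~\ref{thmA} applies.
\end{proof}

Call an irreducible closed subvariety $Z\subset\bX_i$ \emph{new} if its image in $X$ misses $X_1\cup\dots\cup X_{i-1}$. For an irreducible connection $\cL$ on $Z$, let $\cN(Z,\cL)$ be the simple extension to $X$ of the socle of $E(Z,\cL)$. Put
\[
M(Z,\cL)=\Gamma(X,\cN(Z,\cL))\subset E(Z,\cL).
\]

\begin{thm}\label{thmB}
The simple holonomic $\g$-modules are exactly the modules $M(Z,\cL)$ attached to the following data:
\begin{enumerate}[$($i$)$]
\item a block $(\tau,\lambda)$, an index $i$ and a new subvariety $Z\subset\bX_i$;
\item the isomorphism class of an irreducible connection $\cL$ on $Z$ such that $\cN(Z,\cL)$ and $E(Z,\cL)$ satisfy \eqref{eqstar}.
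\end{enumerate}
Different data give non-isomorphic modules.
\end{thm}

\begin{proof}
For a simple holonomic $\cD$-module $\cN$, take the least $i$ with $\cN(X_i)\ne0$. By (F2), $\cN=\cN(Z,\cL)$ for a unique new $Z\subset\bX_i$ and a unique $\cL$. Conversely, for a new $Z\subset\bX_i$ the module $\cN(Z,\cL)$ vanishes on $X_1,\dots,X_{i-1}$. Now apply Theorem~\ref{thmA} and Lemmas~\ref{lem9} and~\ref{lem10}.
\end{proof}

The first half of \eqref{eqstar} is the condition familiar from the reductive case. It is void for regular $\lambda$, in particular for solvable $\g$. The second half is void when $J=A$, in particular for reductive $\g$.

\section{Simple weight modules}\label{s5}

A \emph{weight module} is a module on which $\ft$ acts diagonalizably. We impose no condition on the dimensions of weight spaces. Let $M=\Gamma(X,\cN)$ be as in Theorem~\ref{thmA}, with $\cN(X_i)\ne0$. Then $M\subset\cN(X_i)=\cD(X_i)M$, and $\ad\ft$ is diagonalizable on $\cD(X_i)$. So $M$ is a weight module if and only if $\cN(X_i)$ is.

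\begin{lem}\label{lem12}
For every block and every $i$, a generic $T$-orbit in $\bX_i$ has codimension at most $c(\g,\ft)$.
\end{lem}

\begin{proof}
Let $T_1$ be the identity component of the kernel of the action on $\bX_i$. We must show that $d-\dim T/T_1\le c(\g,\ft)$. The torus $T_1$ acts trivially on $X$ and on the bundle with fiber $W$. So $T_1\subset S$, and $T_1$ acts trivially on $\g/\fs$ and on $W$. Take a Levi subgroup $R$ of $H$ containing $T_1$. As $T_1$ acts trivially on $\fr/\fb$, it centralizes $\fr$.

Choose a $T_1$-invariant $\ell\in\g^*$ which equals $\psi$ on $\n$, vanishes on an $R$-stable complement $W$ of $\n$ in $\fu$, and is regular on $\fr$. Put $\omega=\ell([\cdot,\cdot])$. For a subalgebra $\fa\subset\g$ let $\bar\fa$ be its quotient by the radical of $\omega|_\fa$. Then $\bar\h=W\oplus\bar\fr$ has dimension $2m+2\dim\cB$.

Let $(H_l,\n_l,\psi_l)$ be the chain leading to $\tau$. The orthogonal of $\n_{l+1}$ in $\h_l$ is $\h_{l+1}$, and it contains $\n_{l+1}$. So $\h_{l+1}$ is coisotropic in $\h_l$. Hence $\bar\h_l$ has a $T_1$-stable filtration with quotients $(\h_l/\h_{l+1})^*$, $\bar\h_{l+1}$ and $\h_l/\h_{l+1}$. It follows that $\bar\g$ has dimension $2d$ and that $T_1$ acts trivially on it. The radical $\g_\ell$ of $\omega$ therefore contains all nonzero $T_1$-weight spaces of $\g$. It also contains $\ft_1$.

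Take $\ell'\in\g^*$ which is nonzero on each of these weight spaces, and put $\omega'=\ell'([\cdot,\cdot])$. The subspace $\ft_1$ is isotropic for $\omega'|_{\g_\ell}$ and meets its radical in $\ft_1\cap\ker\ad$. So $\omega'|_{\g_\ell}$ has rank at least $2\dim\ad\ft_1$. For small $\epsilon\ne0$, a Schur complement computation gives
\[
\dim\g-\ind\g\ \ge\ \mathrm{rank}(\omega+\epsilon\omega')\ \ge\ 2d+2\dim\ad\ft_1.
\]
Since $\dim\ad\ft\le\dim T/T_1+\dim\ad\ft_1$, the lemma follows from \eqref{eqc}.
\end{proof}

Let $\cK=\C(t)[\partial_t]$. Its simple modules are the $\cK/\cK\alpha$ with $\alpha$ irreducible. Two irreducible operators are \emph{similar} if they give isomorphic modules. Let $\mathbf B_r$ be the ring of differential operators on $\C[x^{\pm1}]=\C[x_1^{\pm1},\dots,x_r^{\pm1}]$. Its simple modules on which all $x_j\partial_{x_j}$ are diagonalizable are the $x^\nu\C[x^{\pm1}]$, with $\nu\in(\C/\Z)^r$.

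\begin{lem}\label{lem13}
Assume $c(\g,\ft)\le1$. Let $Z\subset\bX_i$ be an irreducible closed $T$-stable subvariety of codimension $k$, whose generic orbits have dimension $r$.
\begin{enumerate}[$($a$)$]
\item We have $\dim Z\le r+1$, and equality holds for only finitely many $Z$.
\item If $\dim Z=r+1$, then inverting the $T$-semi-invariant functions which are nonzero on $Z$ turns $\cD(X_i)$ into
\[
\cK\otimes\mathbf B_r\otimes\bA_k,\qquad \bA_k=\C[y_1,\dots,y_k][\partial_{y_1},\dots,\partial_{y_k}].
\]
The ideal of $Z$ is generated by the $y_l$. Modulo constants, the image of $\ft$ is the span of all $x_j\partial_{x_j}$ and $y_l\partial_{y_l}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T_Z\supset T_1$ be the identity component of the kernel of the action on $Z$. The torus $T_Z/T_1$ acts with finite kernel on the normal space to $Z$ at a general point, so its dimension is at most $k$. By Lemma~\ref{lem12},
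\[
\dim Z-r=d-k-\dim T/T_1+\dim T_Z/T_1\le1.
\]
In the case of equality, the $k$ normal weights of $T_Z$ are linearly independent. Then $Z$ is a component of the fixed locus of $T_Z$. Only finitely many stabilizers occur in $\bX_i$, and claim~(a) follows.

A comparison of tangent spaces shows that the components of $X^{T_Z}$ are orbits of the centralizer of $T_Z$ in $G$. So the variety $Z$ in claim~(b) is unirational, and $\C(Z)^T=\C(t)$ by L\"uroth's theorem.

Let $O$ be the localization of $\cO(\bX_i)$ described in the claim and $\fp\subset O$ the ideal of $Z$. Then $O/\fp=\C(t)[x^{\pm1}]$ for suitable semi-invariants $x_j$. Lift $t$ and the $x_j$ to elements of $O$ of the same weights. Choose semi-invariants $y_1,\dots,y_k\in\fp$ which give a basis of $\fp/\fp^2$ over $O/\fp$. The weights of all $x_j$ and $y_l$ are linearly independent, so each weight occurs in at most one quotient $\fp^a/\fp^{a+1}$. As $\bigcap_a\fp^a=0$, every semi-invariant is a $\C(t)$-multiple of a monomial. Thus $O=\C(t)[x^{\pm1},y]$.

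Lift the vector fields $x_j\partial_{x_j}$ to elements of $\ft$, and lift $\partial_t$ and the $\partial_{y_l}$ to semi-invariant first order operators. The lifts of the $x_j\partial_{x_j}$ commute with all these lifts. Any other commutator of two lifts is a function having the weight of some $y_l^{-1}$ or $y_l^{-1}y_{l'}^{-1}$, so it is zero. This gives the tensor decomposition. An element of $\ft$ differs from the corresponding combination of Euler operators by a central element, that is, by a constant.
\end{proof}

In the situation of Lemma~\ref{lem13}(b), put
\[
E(Z,\nu,\alpha)=(\cK/\cK\alpha)\otimes x^\nu\C[x^{\pm1}]\otimes\C[\partial_{y_1},\dots,\partial_{y_k}].
\]
Each nonzero weight space of this module is a copy of $\cK/\cK\alpha$. The centralizer $A_0$ of $\ft$ in $A$ maps to $\cK[x_j\partial_{x_j},y_l\partial_{y_l}]$. It acts on the space of weight $\mu$ through the homomorphism $\varphi_\mu:A_0\to\cK$ obtained by specializing the Euler operators. This homomorphism does not depend on $\alpha$. Put $J_0=J\cap A_0$.

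If instead $Z$ has a dense orbit, then the twisted differential operators on that orbit are generated by functions and by $\ft$. So they form a copy of $\mathbf B_r$, in which $\ft$ is spanned by the $x_j\partial_{x_j}$ modulo constants. We fix these identifications for each $Z$.

\begin{thm}\label{thmC}
Assume $c(\g,\ft)\le1$. Then every simple weight $\g$-module is holonomic. The following is a complete list of simple weight $\g$-modules, without repetitions. Here the block and the index $i$ are arbitrary, and $Z\subset\bX_i$ is new.
\begin{enumerate}[$($i$)$]
\item The modules $M(Z,\cL)$, where $Z$ is the closure of a $T$-orbit of dimension $r$, $\cL=\C(Z)x^\nu$ with $\nu\in(\C/\Z)^r$, and \eqref{eqstar} holds.
\item The modules $M(Z,\cL)\subset E(Z,\nu,\alpha)$, where $Z$ is one of the finitely many subvarieties of Lemma~\ref{lem13}$($b$)$ and
\[
\cL=\C(Z)x^\nu\otimes_{\C(t)}\cK/\cK\alpha.
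\]
Here $\nu\in(\C/\Z)^r$, and $\alpha\in\cK$ is irreducible and taken up to similarity. We require that $\pi_*\cN(Z,\cL)\neq0$ and that, for some weight $\mu$ of $E(Z,\nu,\alpha)$, the operator $\alpha$ is similar to a right divisor of an element of $1+\varphi_\mu(J_0)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $P$ be a simple weight $\cD(X_i)$-module and $\fp\subset\cO(\bX_i)$ an associated prime of $P$. The vectors killed by a power of $\fp$ form a nonzero submodule, so they exhaust $P$. Hence $\fp$ is the only associated prime. It is $T$-stable because $P$ is graded by the torsion-free group $\ft^*$. Let $Z$ be its zero set. Then $P$ embeds into its stalk at the generic point of $Z$. By Lemma~\ref{lem13}(a) there are two cases.

{\bf Case 1.} The variety $Z$ has a dense orbit.

Restrict to a $T$-stable affine open set which meets $Z$ in this orbit. By Kashiwara's equivalence, the vectors killed by $\fp$ form a simple weight $\mathbf B_r$-module $x^\nu\C[x^{\pm1}]$. So $P$ is the socle of $E(Z,\C(Z)x^\nu)$. Conversely, this socle lies in the direct image of $x^\nu\C[x^{\pm1}]$, so it is a weight module. It determines $\nu$.

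{\bf Case 2.} We have $\dim Z=r+1$.

The localization of $P$ from Lemma~\ref{lem13}(b) is a simple weight module over $\cK\otimes\mathbf B_r\otimes\bA_k$ on which the $y_l$ are locally nilpotent. So it is $E(Z,\nu,\alpha)$, for a unique $\nu$ and a unique similarity class of $\alpha$. The stalk of this module at the generic point of $Z$ is $E(Z,\cL)$, with $\cL$ as in (ii), and $P$ is its socle. Conversely, for any $\nu$ and $\alpha$ the connection $\cL$ is irreducible, being a localization of a simple module. The socle of $E(Z,\cL)$ lies in $E(Z,\nu,\alpha)$, so it is a weight module.

In both cases $P$ is holonomic. By Theorem~\ref{thmB}, it remains to rewrite the second half of \eqref{eqstar} in Case~2. By Lemma~\ref{lem10} we may test it on $E(Z,\nu,\alpha)$. If $0\ne v\in Jv$, then by Lemma~\ref{lem4}(a) every weight vector $v'\in Av$ satisfies $v'\in Jv'$, and hence $v'\in J_0v'$. So the condition says that, for some weight $\mu$, an element of $1+\varphi_\mu(J_0)$ kills a nonzero vector of $\cK/\cK\alpha$. The annihilators of such vectors are exactly the left ideals $\cK\alpha'$ with $\alpha'$ similar to $\alpha$.
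\end{proof}

\begin{exa}
{\rm
For a maximal torus, the numbers $(\dim\g,\ind\g,\dim\ad\ft)$ are $(5,1,1)$ for $\age$ and $\fsl_2\ltimes\C^2$, $(6,2,1)$ for the Schr\"odinger algebra and $\mathfrak e(3)$, and $(8,2,2)$ for $\fsl_3$. So $c=1$ in all these cases. Theorem~\ref{thmC} also covers the Schr\"odinger algebra of $(2+1)$-dimensional space-time, with numbers $(9,3,2)$. In arbitrary rank, it covers $\fsl_2^{\oplus n}$ with any torus of dimension $n-1$, and the semidirect product of the $(2n+1)$-dimensional Heisenberg algebra with the Lie algebra of any $(n-1)$-dimensional torus of $\mathrm{Sp}_{2n}$.
}
\end{exa}

\begin{exa}\label{exage}
{\rm
The algebra $\age$ has a basis $e,h,p,q,z$ with nonzero brackets
\[
[h,e]=2e,\quad[h,p]=p,\quad[h,q]=-q,\quad[e,q]=p,\quad[p,q]=z.
\]
Take $\ell$ with $\ell(z)=\dot z\ne0$, $\ell(p)=0$ and $\ell(e)=1$. Its chain has $\n_1=\langle p,z\rangle$ and $\n_2=\langle e,p,z\rangle$, and it ends with $\fr=0$ and $m=0$. We get $X=Y=\C^*\times\C$, with coordinates $x=e-p^2/2\dot z$ and $p$. Putting $q=-\dot z\partial_p$ and $h+pq/\dot z=2x\partial_x$, we find that $A$ is generated by $x$, $x\partial_x$, $p$ and $\partial_p$. We can take $f=x$, so that $J=xA$.

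The ideal $J_0$ is generated by $xq^2=eq^2-\frac12pq-\frac1{2\dot z}(pq)^2$, which is the element called $t$ in \cite{LMZ}. Thus the conditions on orders of vanishing in \cite[Lemma~1(a)(i)]{LMZ} describe, after clearing denominators, the operators coming from $1+J_0$.
}
\end{exa}

By Theorem~\ref{thmA} and Lemma~\ref{lem12} with $T$ trivial, all simple $\age$-modules come from twisted $\cD$-modules on varieties of dimension at most two. Theorem~\ref{thmB} lists the holonomic ones. Our last statement shows how large the full problem is.

\begin{cor}\label{corage}
Let $P$ be any simple $\bA_2$-module. After a linear symplectic change of the generators $x,\partial_x,p,\partial_p$, the space $\exp(-1/x)P[x^{-1}]$ is a simple $\age$-module via Example~\ref{exage}. This module, together with the change of generators, determines $P$.
\end{cor}

\begin{proof}
A nonzero $v\in P$ is killed by some $Q\in\bA_2$ of total degree $a\ge1$. After a linear symplectic change and a rescaling, $Q$ is monic of degree $a$ in $\partial_x$. Then $x$ acts injectively on $P$. Otherwise we would have $P=\C[\partial_x]\otimes\ker x$, and $Q$ would act injectively. So $P[x^{-1}]$ is a simple $\cD(X)$-module, and its socle over $\bA_2$ is $P$.

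The vector $\exp(-1/x)v$ is killed by the operator obtained from $Q$ by substituting $\partial_x-x^{-2}$ for $\partial_x$. Multiplying this operator on the left by $(-x^2)^a$ gives an element of $1+xA$. By Theorem~\ref{thmA}, the twisted module is simple over $\age$. Since $\cD(X)=A[x^{-1}]$, it determines $P[x^{-1}]$, and hence $P$.
\end{proof}

Stafford \cite{St} constructed non-holonomic simple $\bA_2$-modules. By Corollary~\ref{corage} and Lemma~\ref{lem9}, they give non-holonomic simple $\age$-modules. As $c(\age,0)=2$, the bound in Theorem~\ref{thmC} cannot be raised. We do not know whether every perfect Lie algebra with $c(\g,\ft)\ge2$ has a non-holonomic simple weight module.

\end{document}
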